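\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Sha}{\mathrm{III}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\nr}{\mathrm{nr}}

\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

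\title[Zero-cycles and separated variables]{The local-global principle for zero-cycles on complete intersections with separated variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming the finiteness of Shafarevich--Tate groups, we prove the conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito on zero-cycles for smooth complete intersections of arbitrary degree whose variables separate into sufficiently many blocks, over any number field with a real place. In particular, the Hasse principle and weak approximation for zero-cycles hold for every diagonal hypersurface over $\QQ$ in at least six variables, and for every non-singular system of $r$ diagonal equations of the same degree in at least $(r+1)(r+2)$ variables.

\medskip

\noindent En admettant la finitude des groupes de Tate--Shafarevich, on \'etablit le principe de Hasse et l'approximation faible pour les z\'ero-cycles sur des intersections compl\`etes lisses \`a variables s\'epar\'ees, de degr\'e quelconque, sur tout corps de nombres ayant une place r\'eelle.
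\end{abstract}

\section*{Introduction}

Let $X$ be a smooth, projective, geometrically integral variety over a number field $k$. The known cohomological obstructions do not decide whether $X$ has a rational point. Poonen \cite{P10} showed that the \'etale Brauer--Manin obstruction is insufficient for threefolds, and Harpaz and Skorobogatov \cite{HS14} showed the same for surfaces. A smooth complete intersection of dimension at least $3$ is simply connected and has constant Brauer group, so it carries no such obstruction at all. Yet Lang's conjectures imply that some of these varieties violate the Hasse principle \cite{SW,P01}.

The local-global principle that is expected to hold for all varieties concerns zero-cycles. Colliot-Th\'el\`ene and Sansuc \cite{CS81} and Kato and Saito \cite{KS86} (see \cite{CT95,W12}) conjectured that the complex
\begin{equation*}
\widehat{\CH_0(X)}\longrightarrow\prod_v\widehat{\CH'_0(X_{k_v})}\longrightarrow\Hom(\Br(X),\QQ/\ZZ)\tag{E}
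\end{equation*}
is always exact. Here $\widehat G=\varprojlim G/n$, and $\CH_0'$ means $\CH_0$ at finite places and $\CH_0$ modulo norms from $\mathbb C$ at infinite places. For curves this follows from the finiteness of the Shafarevich--Tate group of the Jacobian \cite{Sa,CT99}. It is also known for many fibrations into rationally connected varieties \cite{Sal,W12,HW}, and Poonen's threefolds do have zero-cycles of degree $1$ \cite{CT10}. Little is known for varieties of general type of dimension greater than $1$. The closest result to ours is that of Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CSS}. Assuming the finiteness of Shafarevich--Tate groups, they find a zero-cycle of degree $1$ on everywhere locally soluble surfaces $y^2=f_1(x_1)f_2(x_2)$, where $f_1$ and $f_2$ have maximal Galois groups and suitable primes of bad reduction.

In this paper we prove the whole conjecture, under the same finiteness assumption, for a class of complete intersections of arbitrary degree. No arithmetic genericity is required of the equations.

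\begin{main}
Assume that Shafarevich--Tate groups of abelian varieties over number fields are finite. Let $k$ be a number field with a real place, and let $r,d\geq1$. For $j=0,\dots,r$ let $\Phi_j$ be an $r$-tuple of forms of degree $d$ over $k$ in a set $\mathbf x_j$ of at least $r+2$ variables, defining a smooth complete intersection of codimension $r$. Suppose that the sets $\mathbf x_j$ are disjoint and that
$$X:\quad\Phi_0(\mathbf x_0)+\dots+\Phi_r(\mathbf x_r)=0$$
is a smooth complete intersection of codimension $r$. For each place $v$ let $z_v$ be a zero-cycle on $X_{k_v}$, all of the same degree $\delta$. Then for any $n\geq1$ and any finite set of places $S$ there is a zero-cycle $z$ of degree $\delta$ on $X$ such that $z=z_v$ in $\CH_0(X_{k_v})/n$ for all $v\in S$. The complex {\rm (E)} is exact.
\end{main}

For $r=1$ this covers all smooth hypersurfaces $F(\mathbf x)=G(\mathbf y)$ with at least three variables on each side. For example, if $m\geq 6$ and the equation
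$$a_1x_1^d+\dots+a_mx_m^d=0$$
has a non-zero solution in every completion of $\QQ$, then it has non-zero solutions in number fields whose degrees have no common factor, however large $d$ is. The theorem also covers systems of $r$ diagonal equations in at least $(r+1)(r+2)$ variables with no vanishing $r\times r$ minor. It remains conditional, and it does not cover a general hypersurface. The real place is used only to ensure that $[k(\mu_\ell):k]$ is even for the odd primes $\ell$ dividing $nd$. Thus the first assertion holds over all number fields when $n$ and $d$ are powers of $2$.

The starting point is Swinnerton-Dyer's treatment of diagonal cubics \cite{SD}: one writes $F=t=G$ and chooses $t$ so that two Selmer groups become small. We use this method in the form given to it by Harpaz and Skorobogatov \cite{HS16}, following Mazur and Rubin \cite{MR07,MR10}. It handles a single twist of prime order. For an arbitrary degree we climb a tower of cyclic covers one step at a time. This requires three further ingredients. First, the curves at the higher steps cover curves of large genus, so we must control Selmer groups of Prym varieties which are not principally polarised (Sections \ref{Prym} and \ref{Selmer}). Secondly, each step needs weak approximation at the previous one. We obtain it from points on many different twists by Nakayama's lemma (Section \ref{WA}). Thirdly, a sum of cycles coming from different twists has to be replaced by one closed point. This is done by smoothing a singular curve (Section \ref{move}), and works unconditionally for any variety. The Main Theorem is deduced in Section \ref{HP}.

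\smallskip
\noindent{\em Conventions.} Shafarevich--Tate groups are assumed finite throughout. We write $\Gamma_k$ for the absolute Galois group of $k$, and refer to \cite{Mi} for arithmetic duality. For a smooth variety $U$ we denote by $\CH_0(U)$ the Chow group of a {\em smooth compactification} of $U$. It is functorial in $U$ and generated by points of $U$. Over a local field, the class modulo $n$ of an effective zero-cycle is locally constant \cite[Lemme 1.8]{W12}; we refer to this as {\em continuity}.

\section{Prym varieties}\label{Prym}

Fix a prime $\ell$ and put $K=k(\mu_\ell)$. In this section and the next we assume that $[K:k]=2$ if $\ell$ is odd. The words {\em eigenvector} and {\em sign} then refer to the action of the generator $c$ of $\Gal(K/k)$. If $\ell=2$, every vector is an eigenvector, signs are to be ignored, and every finite place counts as inert in $K$. We denote places of $k$ by $v$ and places of $K$ above them by $w$. Let $R=\ZZ[\zeta]$, where $\zeta$ is a primitive $\ell$-th root of unity, and let $\phi=1-\zeta$.

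A {\em marked curve} is a smooth, projective, geometrically connected curve $C$ with a point $x\in C(k)$ and a section $u$ of the $\ell$-th power of a line bundle $\cL$. We allow two cases. In the {\em ramified} case the divisor $B$ of $u$ is reduced, does not contain $x$, and has degree $N>0$ divisible by $4\ell$. In the {\em constant} case $\cL=\OO_C$ and $u=1$. A finite place not dividing $\ell$ is {\em good} if these data have good reduction there.

For $s\in k^*$ let $\pi:C^s\to C$ be the cover $s\,y^\ell=u$. Let $J$ be the Jacobian of $C$, and let $P=P^s$ be the kernel of the norm $\Pic^0_{C^s}\to J$. This is an abelian variety, and $R$ acts on $P_K$. Its dual is $P^\vee=\Pic^0_{C^s}/\pi^*J$. The natural polarisation $\lambda:P\to P^\vee$ has kernel $A\simeq J[\ell]$. Put
$$M=P[\phi],\qquad M'=P^\vee[\phi],\qquad Q=M/A.$$
These $\Gamma_k$-modules do not depend on $s$. Over $K$ we have mutually dual exact sequences
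$$0\to A\to M\to Q\to0,\qquad 0\to Q\to M'\to A\to0,$$
where $M\to Q\to M'$ is induced by $\lambda$. For odd $\ell$ the Cartier dual $P^\vee[\ell]/\phi$ of $M$ is identified with $M'$ by $(\zeta-\zeta^{-1})^{\ell-2}$, which anticommutes with $c$. Hence duality pairs eigenspaces of {\em opposite} signs in the cohomology of $M$ and $M'$. It pairs eigenspaces of the same sign in the cohomology of $A$.

In the constant case $Q=0$. In the ramified case let $V^s$ be the $P^s$-torsor of divisor classes on $C^s$ with norm $x$. Let $\widetilde M$ be the group of $\mu_\ell$-invariant geometric divisor classes whose norm is a multiple of $x$, modulo $\pi^*x$. Invariant classes are generated by pull-backs and ramification points, so
$$\widetilde M=H^1(C_{\bar k}\setminus(B\cup x),\mu_\ell)/\langle u\rangle,\qquad\widetilde Q:=\widetilde M/A=\FF_\ell^B/\FF_\ell.$$
The kernels of the degree maps to $\FF_\ell$ are $M\subset\widetilde M$ and $Q\subset\widetilde Q$. The elements of degree $1$ define classes $\theta\in H^1(k,M)$ and $\bar\theta\in H^1(k,Q)$, and $\theta$ maps to $[V^s]$.

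Let $L_w(M)$, $L_w(M')$ and $L_w(A)$ be the local Kummer images over $K_w$ for $\phi$ on $P$, for $\phi$ on $P^\vee$, and for $\lambda$. They depend only on $s\in k_v^*/k_v^{*\ell}$. The first two are orthogonal complements of each other, and the third is its own orthogonal complement. We write $\Sel(M)$, $\Sel(M')$ and $\Sel(A)$ for the corresponding Selmer groups over $K$.

\begin{lem}\label{local}
Let $v$ be good. If $s$ is a unit at $v$, the three groups $L_w$ are the unramified subgroups $H^1_\nr$. If $s$ is a uniformiser, $L_w(M)$ and $L_w(M')$ are complements to $H^1_\nr$. So is $L_w(A)$, provided that $H^0(K_w,M)\to H^0(K_w,Q)$ is surjective.
\end{lem}
\begin{proof}
The first statement is standard. If $s$ is a uniformiser, inertia acts on the Tate module through $\mu_\ell$. Up to uniquely $\ell$-divisible groups we therefore have $P(K_w^\nr)=M$ and $P^\vee(K_w^\nr)=M'$. So no non-zero Kummer class for $\phi$ is unramified. The class for $\lambda$ of $m\in H^0(K_w,M')$ is unramified only if $m\in Q$, and then it is zero by our assumption. Finally, each $L_w$ has half the dimension of the ambient $H^1$.
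\end{proof}

\begin{lem}\label{crit}
Suppose that $\dim\Sel(M)=1$. In the ramified case suppose that $\Sel(A)=0$, and if $\ell=2$ suppose that $C$ has a rational theta characteristic. Then $\Sha(P_K)[\ell]=0$.
\end{lem}
\begin{proof}
The finite $R$-module $G=\Sha(P_K)[\ell^\infty]$ is cyclic, since $\dim G[\phi]\leq1$. In the ramified case put $\lambda_0=\lambda$. In the constant case let $\lambda_0:P_K\to P_K^\vee$ be the isomorphism $\lambda/(\zeta-\zeta^{-1})$ if $\ell$ is odd, and $\lambda/2$ if $\ell=2$. In all cases $\lambda_0$ is injective on $G$, so the Cassels--Tate pairing $\langle a,\lambda_0b\rangle$ on $G$ is non-degenerate.

Let $\ell$ be odd. This pairing is antisymmetric and $c$-invariant in the ramified case, and symmetric and $c$-anti-invariant in the constant case. Hence $[a,b]=\langle a,\lambda_0cb\rangle$ is antisymmetric, and $[\rho a,b]=[a,\rho b]$ for $\rho\in R$. Such a pairing vanishes on a cyclic $R$-module of odd order, so $G=0$.

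For $\ell=2$ it suffices to show that the pairing is alternating. In the constant case $P$ is a quadratic twist of $J$, and $\lambda_0$ comes from the twist of a rational symmetric theta divisor, so this is Tate's theorem. In the ramified case the pairing is pulled back from the Jacobian of $C^s$. The genus $g'$ of $C^s$ is odd because $4\mid N$, and $\deg\pi^*x=2$. So $C^s$ has a rational divisor of degree $g'-1$, and the pairing is alternating by \cite{PS}.
\end{proof}

We shall use curves with large Galois action. Call a good inert place {\em silent} if $H^0(K_w,A\oplus Q)=0$. All the groups $H^1(K_w,-)$ above vanish at such a place.

Suppose that $N$ and the genus are large. The Frobenius $\sigma$ of a good inert place acts on $A$ as a similitude of multiplier $-1$ and permutes $B$. Put $\sigma_K=\sigma^{[K:k]}$. We record some possibilities for these two actions.

For odd $\ell$, write $A$ as a sum of hyperbolic planes. A matrix of trace $1$ and determinant $-1$ on each plane gives $A^{\sigma_K}=0$. Replacing one of these by $\mathrm{diag}(1,-1)$ gives a fixed space with one line of each sign. For $\ell=2$, a non-degenerate quadratic space $A$ of either type is a sum of anisotropic planes and at most one non-split $4$-space. Isometries of orders $3$ and $5$ on the summands give $A^\sigma=0$. Using a reflection on one plane instead gives $\dim A^\sigma=1$.

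A permutation with $j$ cycles, one of them of length prime to $\ell$, has a fixed space of dimension $j-2$ on $Q$. So the cycle type $(1,N-1)$ gives $Q^{\sigma_K}=0$. For $\ell=2$ the type $(1,1,N-2)$ gives $\dim Q^\sigma=1$. For odd $\ell$ the types
\begin{equation}\label{types}
(1,1,1,N-3),\qquad(1,1,N-2),\qquad(2,N-2)
\end{equation}
give $\dim Q^{\sigma_K}=2$, with signs $(+,+)$, $(+,-)$ and $(-,-)$ respectively.

\begin{prop}\label{generic}
For $i=1,\dots,n$ let $Y_i$ be a smooth, projective, geometrically simply connected surface with a point $x_i\in Y_i(k)$. Let $\cL_i\in4\Pic(Y_i)$ be ample, and let $u_i$ be a section of $\cL_i^\ell$ with smooth divisor $D_i\not\ni x_i$. Let $m$ be large in terms of these data over $\bar k$, and let $\Lambda_i$ be the system of curves in $|\omega_{Y_i}\otimes\cL_i^{2m}|$ through $x_i$. Then there are distinct inert places $v_i',v_i''$ outside any given finite set, and marked curves $C_i\in\Lambda_i(k)$, with the following properties.
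\begin{enumerate}
\item $\Gamma_K$ acts on the $A_i$ and $B_i$ through the full group $\prod_iH_i\times\Sym(B_i)$. Here $H_i=\mathrm{Sp}(A_i)$ for odd $\ell$. For $\ell=2$, $H_i$ is the orthogonal group of the theta characteristic $(\omega_{Y_i}\otimes\cL_i^m)|_{C_i}$.
\item The kernel $\Delta$ of this action acts non-trivially on each $M_i$.
\item At $v_i'$, respectively $v_i''$, the point $C_i\in\Lambda_i(k)$ meets the discriminant transversally at a general point of the locus of nodal curves, respectively of curves tangent to $D_i$. Both places are silent for $C_j$, $j\neq i$. If $\ell$ is odd, the decomposition group of $v_i''$ acts on $\widetilde M_i$ through a group of order prime to $\ell$.
\end{enumerate}
The curves can be chosen one after another, each subject to non-empty open conditions at finitely many other places.
\end{prop}
\begin{proof}
We drop the index $i$ and compute the geometric monodromy. The discriminant in $\Lambda$ has two geometrically irreducible components, the nodal locus and the tangency locus. Loops around them generate the monodromy group. The first kind act by Dehn twists and fix $B$. The second kind act trivially on $A$ and by transpositions on $B$. Since $D$ is irreducible, the action on $B$ is transitive, so these transpositions generate $\Sym(B)$.

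A general pencil in $\Lambda$ is a Lefschetz pencil. As $Y$ is simply connected, its vanishing cycles span $H_1(C,\ZZ)$ and are conjugate. For large $m$ there are vanishing cycles forming an $E_6$ diagram. By Janssen's theorem (\cite{Ja}, see also \cite{Be,BS}), the monodromy on $H_1(C,\ZZ)$ is then the full stabiliser of the theta characteristic. So the monodromy on $(A,B)$ is $H\times\Sym(B)$.

Consider a curve with a node at a general point of $D$. In local coordinates with $D=\{\xi+\eta=0\}$ it has the deformations $(\xi-a)(\eta-a)=b$. These are annuli with two branch points. The circle $\gamma$ which vanishes at $b=0$ separates the two points. The half-twist $h$ around $b=a^2$ therefore changes the class of $\gamma$ in $H_1(C\setminus B)$ by the difference of the loops around them. Since $\gamma\neq0$ in $H_1(C,\FF_\ell)$, the Dehn twists in $\gamma$ and $h(\gamma)$ act differently on $M$. They act in the same way on $(A,B)$. Thus (1) and (2) hold geometrically.

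By Chebotarev's theorem for finite fields, for every large inert $v$ each $\Lambda_j(\FF_v)$ contains a curve with silent Frobenius. The two loci in (3) have general points over all large finite fields. For the last condition in (3), note that $h$ has order $2$ on $\widetilde M$. The decomposition group along the tangency locus, modulo $\langle h\rangle$, is the group of a Galois cover of an open part of this locus. We include $K$ in this cover. The locus is geometrically irreducible, so some element of the group is non-trivial on $K$. A suitable $\ell$-power of it has order prime to $\ell$ and is still non-trivial on $K$. By Chebotarev's theorem it is the Frobenius of an $\FF_v$-point for infinitely many $v$.

Having chosen the $v_i'$ and $v_i''$, we see that (3) is a non-empty open condition on each curve at these places. We conclude by Hilbert's irreducibility theorem with weak approximation, applied to $\Lambda_i$ over the splitting field of $\mu_\ell$ and $\widetilde M_1,\dots,\widetilde M_{i-1}$.
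\end{proof}

For the rest of this section $C$ is one of the curves $C_i$.

\begin{lem}\label{special}
Let $v$ be $v_i'$ or $v_i''$. If $s$ is a unit at $v$, then the three groups $L_w$ equal $H^1_\nr$, and $\theta$ is unramified at $v$. The first assertion also holds when $u$ is replaced by $1$. If $\ell$ is odd, $v=v_i''$ and $s$ is a uniformiser, then the groups $L_w$ are complements to $H^1_\nr$ and $\theta_w=0$. Moreover, in this case $\dim H^0(K_w,A)$ is even and $\dim H^0(K_w,M)$ is odd.
\end{lem}
\begin{proof}
Let $s$ be a unit. A generator $\tau$ of tame inertia acts as the geometric local monodromy. The curve $C^s$ acquires either one $\mu_\ell$-orbit of nodes or one singularity $y^\ell=\xi^2$. So $\tau-1$ has $R$-rank at most $1$ on the Tate module of $P$. It has rank exactly $1$ on both $M$ and $\widetilde M$. Hence its image in the Tate module is a direct summand, and the component groups of $P$ and $P^\vee$ have order prime to $\ell$. This gives $L_w=H^1_\nr$. It also shows that $\tau$ fixes an element of degree $1$ in $\widetilde M$. For $u=1$ the same argument applies at $v_i'$, and $v_i''$ is good.

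In the remaining case the decomposition group acts semisimply on $\widetilde M$, so $\theta_w=0$. The Tate module is the sum of a part on which $\tau=1$ and a part on which $\tau\equiv-1$ modulo $\phi$. After twisting, the inertia invariants of $P[\ell^\infty]$ are $M^\tau$, and the proof of Lemma \ref{local} applies. A semisimple symplectic transformation has a fixed space of even dimension. On the other hand, $Q^\tau$ has odd dimension $N-3$ and a non-degenerate invariant symmetric form. So the eigenvalues $\pm1$ of Frobenius on $Q^\tau$ have odd total multiplicity.
\end{proof}

We now name three kinds of good inert places, all required to be silent for the curves other than $C$.
\begin{itemize}
\item {\em Type $A$}: the cycle type is $(1,N-1)$ and $\dim A^{\sigma_K}=[K:k]$, with one line of each sign.
\item {\em Type $Q$}: $A^{\sigma_K}=0$, and the cycle type is $(1,1,N-2)$ if $\ell=2$, or one of \eqref{types} if $\ell$ is odd.
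\item {\em Cyclic type}: $A^{\sigma_K}=0$ and $\sigma$ is an $N$-cycle.
\end{itemize}
All of them exist by Proposition \ref{generic}(1). At a place of type $Q$, Frobenius fixes an element of degree $1$ in $\widetilde Q$, so $\theta_w=0$. At a place of cyclic type, an element of $\widetilde Q$ fixed by $\sigma_K$ is an arithmetic progression along each cycle. It has degree $0$ since $4\ell\mid N$, so $\bar\theta_w\neq0$. At places of these two types $M$, $Q$ and $M'$ have the same local cohomology.

\begin{lem}\label{cheb}
$(i)$ Let $b_1,\dots,b_j\in H^1(K,A)$ be independent eigenvectors. There are infinitely many places of type $A$ where $\theta$ vanishes and the $b_h$ take prescribed values in the corresponding eigenspaces of $H^1_\nr$.

$(ii)$ Let $b_1,\dots,b_j\in H^1(K,M')$ be eigenvectors which are independent modulo $\bar\theta$, at most one of them lying outside $H^1(K,Q)$. There are infinitely many places of type $Q$, with any given pair of signs, where the $b_h$ take prescribed values in the corresponding eigenspaces of $H^1_\nr$.
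\end{lem}
\begin{proof}
The $\Gamma_K$-modules $A$, $Q$ and $\Hom(Q,A)$ are absolutely simple and pairwise non-isomorphic. We have $H^1(H,A)=0$, because $-1\in H$ for odd $\ell$, and by \cite{Pol} for $\ell=2$. For large $N$ the restriction $H^p(S_N,\FF_\ell)\to H^p(S_{N-1},\FF_\ell)$ is bijective for $p\leq2$. By Shapiro's lemma $H^0(S_N,\widetilde Q)=H^1(S_N,\widetilde Q)=0$, so $H^1(S_N,Q)=\langle\bar\theta\rangle$. Thus restriction to $\Delta$ is injective on $H^1(K,A)$ and has kernel $\langle\bar\theta\rangle$ on $H^1(K,Q)$.

The action on $\widetilde M$ gives an equivariant homomorphism $\Delta\to\Hom(\widetilde Q,A)$. The only simple quotient of the target is $\Hom(Q,A)$, so the map is surjective by Proposition \ref{generic}(2). In case $(i)$, the map $\Delta\to\Hom(\widetilde Q,A)\oplus A^j$ is onto the largest semisimple quotient, hence is surjective. Take $\sigma\in\Gamma_k$ of type $A$. It fixes an element of degree $1$ in $\widetilde Q$. Multiplying $\sigma$ by an element of $\Delta$, we can make it fix a lift of this element to $\widetilde M$, and can prescribe the $b_h(\sigma)$. Now apply Chebotarev's theorem.

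For $(ii)$ let $\Delta_1\subset\Delta$ be the kernel of the action on $M$. As $\Delta/\Delta_1=\Hom(Q,A)$, the statements about restriction remain true for $\Delta_1$. By Proposition \ref{generic}(2) the extension $M'$ is non-split, so its only simple quotient is $A$. Hence the $b_h$ map $\Delta_1$ onto $Q^j$ or onto $M'\oplus Q^{j-1}$, and we conclude as before.
\end{proof}

\section{Selmer groups}\label{Selmer}

Let $C_1,\dots,C_n$ be as in Proposition \ref{generic}. We consider either these marked curves (the ramified case), or the same curves with every $u_i$ replaced by $1$ (the constant case). In both cases the words good and silent, and the types of places, refer to the original marked curves.

Let $S\subset\Sigma$ be finite sets of places. We assume that $\Sigma$ contains none of the $v_i',v_i''$, but contains all other bad places and all places dividing $2\ell\infty$. Fix $s_v\in k_v^*$ for $v\in\Sigma$. In the constant case we take $s_v=1$. In the ramified case we assume that $V_i^{s_v}(k_v)\neq\emptyset$ for all $i$, and that $C_i^{s_v}(k_v)\neq\emptyset$ if $v$ is archimedean.

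\begin{thm}\label{twist}
After replacing $k$ by a suitable quadratic extension different from $K$ if $\ell$ is odd, there are sets $\cY_i\subset H^1(K,M_i)$ whose localisations span $\bigoplus_{w|S}L_w(M_i)$, with the following property. For each $i$ choose $y_i\in\cY_i$; in the ramified case $y_i=\theta_i$ is also allowed. Then there is $s\in k^*$, with $s/s_v\in k_v^{*\ell}$ for $v\in S$, such that for every $i$:
\begin{enumerate}
\item $y_i$ is the Kummer class of a point of $P_i^s(K)$; in particular $V_i^s(K)\neq\emptyset$ if $y_i=\theta_i$;
\item every $K$-point of the Picard scheme of $C_i^s$ comes from a divisor over $K$.
\end{enumerate}
In the constant case with $\ell=n=2$ one can take $s=s_1s_2$, where $s_1,s_2$ are independent modulo squares, are squares at $S$, and $y_i$ is also the Kummer class of a point of $P_i^{s_i}(k)$.
\end{thm}
\begin{proof}
{\em Step 1: the quadratic extension.} Let $\ell$ be odd and write $K=k(\sqrt D)$. By Dirichlet's theorem there is $a\in k^*$ with the following classes modulo local squares. It equals $D$ at $\Sigma$ and $1$ at the $v_i''$. At the $v_i'$ it equals $1$ in the ramified case and a uniformiser in the constant case. It has odd valuation at exactly one other place. Let $F=K(\sqrt a)$, with quadratic subfields $k_1,k_2,k_3$ over $k$.

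We use the parity formula of T. and V. Dokchitser \cite{DD} for the Brauer relation of $\Gal(F/k)$. For the Jacobian $J$ of a curve with a rational point it expresses $\operatorname{rk}J(F)$ modulo $2$ as a sum of local terms. A place with cyclic decomposition group contributes $0$. A semistable place contributes the $2$-adic valuation of
$$c_v(F)\,c_v(k)^2/c_v(k_1)c_v(k_2)c_v(k_3),$$
where $c_v$ is the product of the Tamagawa numbers above $v$. For $J_i$ the only possible contribution is that of $v_i'$ in the constant case. There the component group over an extension of ramification index $e\leq2$ is $\ZZ/e$, so the quotient is $2/(1\cdot2\cdot2)$.

We replace $k$ by $k(\sqrt a)$ and $K$ by $F$. Then $\dim\Sel_\ell(J_i/K)$ is even in the ramified case and odd in the constant case, and all places above $\Sigma$ split in $K$. Properties (1) and (2) of Proposition \ref{generic} persist, because $k(\sqrt a)$ is ramified at a good place. Lemma \ref{special} persists above $v_i'$ and $v_i''$. We keep the name $v_i''$ for one of the two places above it.

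{\em Step 2: local data.} A {\em datum} is a finite set of places $T$, containing $\Sigma$ and all bad places, with classes $s_v\in k_v^*/k_v^{*\ell}$ for $v\in T$. It defines Selmer groups, with unramified conditions outside $T$. We start with the given $s_v$, and with $s_v=1$ at the remaining bad places. To {\em add} a place means to put it in $T$ with $s_v$ a uniformiser.

We claim that the local conditions of any datum come from some $s\in k^*$. We ask that $s$ have the class $s_v$ for $v\in T$, except that for $\ell=2$ we only ask for even valuation at the $v_i'$ and $v_i''$. This does no harm by Lemma \ref{special}. Outside $T$ we ask that $\ell$ divide the valuation of $s$, except at places silent for all the curves. By Poitou--Tate duality it suffices to show that a character $\chi:\Gamma_k\to\ZZ/\ell$ satisfying the dual conditions is trivial. It vanishes on almost all silent Frobenius elements, hence on a coset of $\Delta$, hence on $\Delta$. For odd $\ell$ the group $\Gamma_k/\Delta$ has no quotient of order $\ell$. For $\ell=2$ it is normally generated by the inertia groups of the $v_i'$ and $v_i''$, where $\chi$ is unramified. This proves the claim.

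From now on we work with one curve $C=C_i$, and change the datum only at places which are silent for the other curves. We shall use the following consequence of reciprocity.
\begin{itemize}
\item[$(*)$] Suppose we add a good place as in Lemma \ref{local}. If the dual Selmer group maps onto $H^1_\nr$ there, then the new Selmer group is the kernel of localisation on the old one. In any case it contains this kernel with codimension at most $\dim L_w$. Both statements hold in each eigenspace separately.
\end{itemize}

{\em Step 3: parity.} In the ramified case we run the construction in two ways. To obtain $\theta$ we do nothing for the moment. To obtain the elements of $\cY_i$ we add one place $v_0$ of cyclic type; then $\bar\theta$ violates the local condition for $M'$ at $v_0$.

Still in the ramified case, let $\ell$ be odd and put
$$\epsilon=\dim\Sel(M)^+-\dim\Sel(M')^-.$$
By the Greenberg--Wiles formula over $k$, changing $L_w(M)$ at an inert place from $H^1_\nr$ to a complement changes $\epsilon$ by
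$$\dim H^0(K_w,M)^--\dim H^0(K_w,M)^+.$$
This is odd at $v_i''$ by Lemma \ref{special}, and even at places of types $A$ and $Q$. We choose $s_v$ at $v_i''$ to be $1$ or a uniformiser so that $\epsilon$ is odd. It stays odd in what follows.

For odd $\ell$ we also need the parity of $\dim\Sel(A)$, in both cases. Two self-dual systems of local conditions $L_w$, $L'_w$ on $J[\ell]$ give Selmer groups whose dimensions differ by $\sum_w\dim L_w/(L_w\cap L'_w)$ modulo $2$, see \cite[Thm. 1.4]{MR07}. Compare $\Sel(A)$ with $\Sel_\ell(J/K)$. The split places cancel in pairs. An inert place contributes $0$ or $\dim H^0(K_w,A)$, which is even for all the places that we use. So $\dim\Sel(A)$ is always even in the ramified case and odd in the constant case.

{\em Step 4: reducing $\Sel(A)$.} Let $y=0$ in the ramified case, and let $y$ be a non-zero eigenvector in $\Sel(A)$ in the constant case. We show that $\Sel(A)=\langle y\rangle$ can be achieved by adding places of type $A$ where $\theta$ vanishes.

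In each non-zero eigenspace of $\Sel(A)/\langle y\rangle$ choose a non-zero class and lift it to an eigenvector. By Lemma \ref{cheb}$(i)$ add a place where these are non-zero and $y$ vanishes. For $\ell=2$ the dimension drops by $1$ by $(*)$. For odd $\ell$ let $\rho^\pm$ be the dimensions of the eigenspaces of $\Sel(A)/\langle y\rangle$. Their sum is even. If both are positive, both drop by $1$. If one is zero, the other drops by $1$, and the first becomes $1$ by $(*)$ and parity; then both are positive. So the process ends with $\rho^\pm=0$.

In the ramified case we carry this out now. Afterwards we add only places of type $Q$, so $\Sel(A)$ remains zero. Hence $\lambda:\Sel(M)\to\Sel(M')$ is injective. The two groups have the same dimension: realise the datum by some $s$, and note that $P_K$ and $P^\vee_K$ have the same rank, no $\ell$-torsion, and dual Shafarevich--Tate groups. Therefore
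\begin{equation}\label{iso}
\Sel(M')=\lambda\Sel(M)\subset H^1(K,Q).
\end{equation}
For odd $\ell$ it follows that $\dim\Sel(M)\equiv\epsilon$ is odd.

{\em Step 5: creating a class.} Let $\alpha$ be a non-zero linear form on $\bigoplus_{w|S}L_w(M)$ which factors through one eigenspace, of sign $\eta$. In the ramified case assume that $v_0$ has been added. We arrange that $\alpha(y)\neq0$ for some $y\in\Sel(M)^\eta$.

Suppose that $\alpha$ vanishes on $\Sel(M)$. By Poitou--Tate duality $\alpha$ is the sum of the local pairings with an eigenvector $b\in H^1(K,M')$ which satisfies the local conditions outside $S$. We have $b\notin\Sel(M')$ since $\alpha\neq0$. In the ramified case the span of $b$ and $\Sel(M')$ does not contain $\bar\theta$, because of $v_0$. By Lemma \ref{cheb} and \eqref{iso} there is a new place $w$ where $\Sel(M')$ vanishes and $b$ does not. We take it of type $Q$ with signs $(-\eta,-\eta)$ in the ramified case, and of type $A$ in the constant case.

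Every class that represents $\alpha$ lies in $b+\Sel(M')$, so is non-zero at $w$. By duality there is $y\in H^1(K,M)^\eta$ with $\alpha(y)\neq0$ which satisfies all local conditions away from $w$. It is ramified at $w$. It remains to see that $y_w\in L_w(M)$ once this place is added.

For odd $\ell$ in the ramified case, $L_w(M)$ is the whole $\eta$-eigenspace. For odd $\ell$ in the constant case, this eigenspace is a hyperbolic plane for the symmetric Tate pairing. Its only isotropic lines are the unramified line and $L_w(M)^\eta$, and $y_w$ is isotropic by reciprocity.

For $\ell=2$ we argue in the same way with a quadratic form. Let $\lambda_0$ be as in Lemma \ref{crit}. The pull-back of the Poincar\'e bundle by $(1,\lambda_0)$ has a theta group, which gives a quadratic map $q:H^1(-,M)\to\Br(-)$. Its bilinear form is $y\cup\lambda_0y'$, and it vanishes on Kummer images \cite[\S4]{PR}. The bundle is totally symmetric, so $-1$ acts trivially on the part of the theta group above $P[2]$ \cite[\S2]{Mu}. Hence $q$ does not depend on $s$ (compare \cite{Mo}). The plane $H^1(k_w,M)$ is non-degenerate, and $q$ vanishes on its two lines $H^1_\nr$ and $L_w(M)$. So $q$ is non-zero on the third non-zero vector. Reciprocity gives $q(y_w)=0$, as required.

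Let $\cY_i$ consist of one class $y$ for each $\alpha$, each with its own datum. The span of their localisations is $c$-stable and is killed by no $\alpha$, so it is all of $\bigoplus_{w|S}L_w(M)$.

{\em Step 6: reducing $\Sel(M)$ to $\langle y\rangle$.} In the constant case this is Step 4. In the ramified case let $y$ be either the class from Step 5 or $\theta$. Note that $\theta$ satisfies all our local conditions except at $v_0$. If $\Sel(M)\neq\langle y\rangle$, choose $[K:k]$ eigenvectors $x_h\in\Sel(M)$ independent modulo $y$. For odd $\ell$ this is possible because the dimension is odd. By Lemma \ref{cheb}$(ii)$ there is a place of type $Q$ where the $\lambda x_h$ form a basis of $H^1_\nr$ and $y$ vanishes. Indeed, if $y=\theta$ the vanishing is automatic, and otherwise $\bar\theta\notin\Sel(M')$. Adding this place lowers the dimension by $(*)$ and keeps $y$. We repeat until $\Sel(M)=\langle y\rangle$.

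{\em Step 7: conclusion.} The changes made for one curve do not affect the others. So we can combine the data of $y_1,\dots,y_n$ and realise the result by some $s$. Lemma \ref{crit} gives (1).

Statement (2) is clear in the constant case, as $C_i(k)\neq\emptyset$. In the ramified case $V_i^s(K_w)\neq\emptyset$ for all $w$ with at most one exception. Over a $p$-adic field a curve of period $1$ has index at most $2$, and index $1$ if its genus is odd \cite[Thm. 7]{Li}. The index of $C_i^s$ divides $\ell$, and its genus is odd if $\ell=2$. So the obstruction in $\Br(K)$ to representing a class by a divisor vanishes at all places but one, and is therefore zero.

For the last statement, choose $s_1$ by Step 2 for the datum of $y_1$, with trivial class at the places added for $y_2$. Choose $s_2$ symmetrically. Adding silent places makes them independent. Then $s_1s_2$ realises the combined datum.
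\end{proof}

Fix $a\geq1$ and put $\cP_i=\bigoplus_{w|S}P_i^{s_v}(K_w)/\ell^a$. For $s$ as in the theorem, a choice of local $\ell$-th roots of $s/s_v$ gives maps $P_i^s(K)\to\cP_i$.

\begin{cor}\label{nak}
Let $I\subset\{1,\dots,n\}$ be non-empty, and equal to the whole set in the constant case. Let $s$ run over the elements given by Theorem \ref{twist} for $y_i\in\cY_i$ $(i\in I)$ and $y_i=\theta_i$ $(i\notin I)$. Then the images of $\bigotimes_{i\in I}P_i^s(K)$ generate $\bigotimes_{i\in I}\cP_i$. For $\ell=2$ it is enough to use one point with Kummer class $y_i$ in each factor.
\end{cor}
\begin{proof}
The tensor products are over $\ZZ$. The images generate a module over $\bigotimes_IR$. It maps onto $\bigotimes_I\cP_i/\phi$, because $\cP_i/\phi=\bigoplus_{w|S}L_w(M_i)$. As $\phi$ is nilpotent on each $\cP_i$, Nakayama's lemma applies.
\end{proof}

\section{A moving lemma}\label{move}

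In this section $k$ is any number field.

\begin{prop}\label{moving}
Let $\pi:U'\to U$ be a finite \'etale morphism of smooth geometrically integral $k$-varieties of positive dimension. Let $S$ be a finite set of places, $n\geq1$, and $K/k$ a finite extension. Suppose that $z\in\CH_0(U)$ and $z'_v\in\CH_0(U'_{k_v})$ satisfy $\pi_*z'_v=z$ for $v\in S$. Then there are a finite extension $L/k$ linearly disjoint from $K$, a point $\xi\in U(L)$, and lifts $\xi_w\in U'(L_w)$ of $\xi$ at all places $w$ of $L$ above $S$, such that
$$\sum_{w|v}N_{L_w/k_v}(\xi_w)=z'_v\quad\text{in }\CH_0(U'_{k_v})/n\quad\text{for all }v\in S.$$
\end{prop}
\begin{proof}
Let $e=\deg\pi$. We may shrink $U$. By flattening and resolution, extend $\pi$ to a finite flat morphism $X'\to X$ with $X$ smooth and projective. For a curve $Z$ over $X$ we write $Z'=Z\times_XX'$. We shall use the following remark twice.
\begin{itemize}
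\item[$(**)$] Let $Z$ be a smooth projective curve over $X_{k_v}$, each component of which meets the inverse image of $U$. Then a general member $E'$ of a very ample linear system on $Z'$ is reduced, lies over $U$, and maps isomorphically onto $E=\pi_*E'$.
\end{itemize}
Indeed, $Z'$ is reduced, and a general hyperplane does not contain two points of any one fibre of $Z'\to Z$.

{\em Step 1: local curves.} Represent $z$ and $z'_v$ by cycles on $U$ and $U'$. By the moving lemma for higher Chow groups of smooth projective varieties \cite[Part I, II.3.5]{Le}, the equivalence of $z$ and $\pi_*z'_v$ is given by curves meeting $U$ and functions which are invertible outside $U$. Take the disjoint union of the normalisations of these curves. For each point $x'$ of $z'_v$ add a line $\PP^1_{k_v(x')}$ mapping to $\pi(x')$. We get a smooth projective curve $Z_v\to X_{k_v}$ and divisors $a_v$ on $Z_v$ and $a'_v$ on $Z'_v$, lying over $U$, such that $a_v\sim\pi_*a'_v$. They push forward to the cycles $z$ and $z'_v$.

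The image of $\supp(a_v)$ lies in a set $T_v=\supp(z)_{k_v}\sqcup T_v^0$, where $T_v^0\subset U_{k_v}$ is a finite transversal complete intersection of hypersurfaces of degree independent of $v$. For $t\in T_v$ and $\mu\neq0$, let $d_\mu(t)$ be the degree over $k_v(t)$ of the set of points above $t$ having multiplicity $\mu$ in $a_v$. Then $\sum\mu\,d_\mu(t)$ is the multiplicity of $t$ in $z$. Adding lines $\PP^1_{k_v(t)}$ with divisors of degree $0$, we arrange that $d_\mu(t)$ depends only on $\mu$ and on this multiplicity, and not otherwise on $t$ or $v$.

Embed $Z_v$ in $\PP^3$ so that $\OO(1)\otimes\omega_{Z_v}^{-1}$ is an $e$-th power. This embeds $Z_v$ in $W_{k_v}$, where $W=X\times\PP^3$. The cycles $a_v$ are now local points of one smooth $k$-variety $\mathcal C$. It parametrises a complete intersection $T^0$ as above, together with disjoint \'etale subschemes of $\PP^3\times(\supp(z)\sqcup T^0)$ of relative degrees $d_\mu$. The choices of $T^0$ form an open subset of an affine space of equations. The fibres over its rational points are open in products of Weil restrictions of symmetric powers of $\PP^3$, so they are rational. Thus $\mathcal C$ satisfies weak approximation.

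{\em Step 2: a singular complete intersection.} Let $q=\dim W-1$. Choose sufficiently ample bundles $\mathcal D$ and then $\mathcal D'$ on $W$, such that
$$\omega_W\otimes\mathcal D^{q-1}\otimes\mathcal D'\otimes\OO_{\PP^3}(-1)$$
is an $e$-th power. We drop the index $v$. General sections $h_1,\dots,h_{q-1}$ of $\mathcal I_Z\otimes\mathcal D$ define a surface which is smooth along $Z$. By adjunction, the conormal bundle of $Z$ in this surface, twisted by $\mathcal D'$, is
$$\omega_Z^{-1}\otimes(\omega_W\otimes\mathcal D^{q-1}\otimes\mathcal D')|_Z.$$
This is $\mathcal E^e$ for some $\mathcal E$ of large degree on each component. By $(**)$ applied to $\pi^*\mathcal E$, it has a section whose divisor $E$ is reduced, avoids $a$ and $\pi(\supp a')$, and lifts isomorphically to some $E'\subset Z'$. By Serre vanishing this section comes from a section $h_q$ of $\mathcal I_Z\otimes\mathcal D'$. We may assume that $h_q$ vanishes on no component of the surface. Then $h_1,\dots,h_q$ define a curve $\Gamma_0=Z\cup Z^\flat$ with $Z\cap Z^\flat=E$ as schemes.

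Write $a-\pi_*a'=\dv(f)$. Choose a rational function $f'$ on $Z'$ which is invertible outside $U'$, equals $f$ on $E'$, and equals $1$ on the rest of $\pi^{-1}(E)$. Put $b'=a'+\dv(f')$. The function $f/N(f')$ equals $1$ on $E$, so it extends by $1$ to $\Gamma_0$. Hence $a-\pi_*b'$ is a principal Cartier divisor on $\Gamma_0$. The divisors $a$ and $b'$ lie in the smooth loci of $\Gamma_0$ and $\Gamma'_0$, and $b'$ has class $z'_v$.

{\em Step 3: smoothing.} The tuples $(h_1,\dots,h_q)$ vanishing on the support of a cycle in $\mathcal C$ form a vector bundle over $\mathcal C$. Over the henselisation of its total space at our $k_v$-point we have a proper flat family of curves, and $a$ and $b'$ extend to relative divisors. The bundle $\OO(a-\pi_*b')$ is trivial on the closed fibre. By proper base change and the Kummer sequence it is an $ne$-th power. This remains true on an \'etale neighbourhood, hence at all nearby $k_v$-points.

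By weak approximation and Bertini's theorem we obtain a smooth geometrically connected curve $\Gamma\subset W$ over $k$ with a divisor $a$. For $v\in S$ we also have divisors $b'_v$ on $\Gamma'_{k_v}$ and $c_v$ on $\Gamma_{k_v}$, lying over $U$, with $a\sim\pi_*b'_v+ne\,c_v$. By continuity $b'_v$ has class $z'_v$ modulo $n$.

Let $H$ be a divisor of large degree on $\Gamma$, lying over $U$. Apply $(**)$ to $b'_v+n\pi^*(c_v+H)$. We get a reduced member $E_v$ of $|a+neH|$ over $k_v$ which lifts to a cycle of class $z'_v$ modulo $n$. By Hilbert's irreducibility theorem, $|a+neH|$ contains a closed point which is close to every $E_v$ and whose residue field $L$ is linearly disjoint from $K$. Since $\pi$ is \'etale over $U$, the lifts persist, and continuity finishes the proof.
\end{proof}

\section{Weak approximation}\label{WA}

Fix a prime $\ell$. A number field $k$ is {\em admissible} if $\ell=2$ or $[k(\mu_\ell):k]$ is even. Such a field has an extension of degree prime to $\ell$ to which Sections \ref{Prym} and \ref{Selmer} apply, namely the subfield of index $2$ in $k(\mu_\ell)$ when $\ell$ is odd.

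Let $S$ be a finite set of places. A family $z_v\in\CH_0(U_{k_v})$, $v\in S$, is called {\em global} if for every $a\geq1$ it is congruent modulo $\ell^a$ to an element of $\CH_0(U)$. Global families form a group, stable under direct images and norms. A family is global if a multiple of it prime to $\ell$ is global, or if it becomes global over an extension of degree prime to $\ell$.

\begin{prop}\label{symbols}
Let $k$ be admissible. Let $Y_1$ and $Y_2$ be smooth, projective, geometrically simply connected varieties of dimension at least $2$, with zero-cycles of degree prime to $\ell$. For $v\in S$ let $p_{i,v}$ be a zero-cycle of degree $0$ on $Y_{i,k_v}$. Then the family $(p_{1,v}\times p_{2,v})$ on $Y_1\times Y_2$ is global.
\end{prop}
\begin{proof}
Fix $a$. By Proposition \ref{moving} for the identity map, $Y_1\times Y_2$ has a point over an admissible extension of degree prime to $\ell$. So we may assume that there are points $x_i\in Y_i(k)$ and that $[K:k]\leq2$. Cut $Y_i$ by hypersurfaces passing through $x_i$ and close to the supports of the $p_{i,v}$. By continuity and Lefschetz's theorem we may assume that $Y_i$ is a surface. In the same way we may assume that the $p_{i,v}$ lie on curves $C_i$ given by Proposition \ref{generic}, for any choice of $\cL_i$ and $u_i$. We apply the constant case of Theorem \ref{twist}.

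Let $\ell$ be odd. For $w|S$ the group $P_i^s(K_w)$ consists of the tuples $(a_g)_{g\in\mu_\ell}$ in $J_i(K_w)$ with sum zero. The rule $(a_g)\otimes(b_g)\mapsto\sum_ga_g\times b_g$, applied at each place, defines a homomorphism
$$\cP_1\otimes\cP_2\longrightarrow\bigoplus_{w|S}\CH_0((C_1\times C_2)_{K_w})/\ell^a.$$
Its image contains our family: take $(p_1,-p_1,0,\dots)$ and $(p_2,0,-p_2,0,\dots)$. It sends a tensor product of two global points to the norm from $K(\sqrt[\ell]s)$ of their product. So the result follows from Corollary \ref{nak}.

For $\ell=2$ this argument loses a factor of $2$, and we use the last statement of Theorem \ref{twist}. Let $F=k(\sqrt{s_1},\sqrt{s_2})$, and let $\sigma_i\in\Gal(F/k)$ change the sign of $\sqrt{s_i}$ only. Let $p_i\in P_i^s(k)$ and $p'_i\in P_i^{s_i}(k)$ have Kummer class $y_i$, and view them in $J_i(F)$. Then $p_i+p'_i=2b_i$ for some $b_i\in J_i(F)$. Since $J_i(F)[2]=0$, we have
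$$\sigma_1b_1=-b_1,\quad b_1-\sigma_2b_1=p_1,\qquad\sigma_2b_2=-b_2,\quad b_2-\sigma_1b_2=p_2.$$
The places of $S$ split in $F$. So at each of them $N_{F/k}(b_1\times b_2)$ is
$$\sum_{\sigma}\sigma b_1\times\sigma b_2=(b_1-\sigma_2b_1)\times(b_2-\sigma_1b_2)=p_1\times p_2.$$
We conclude by Corollary \ref{nak}.
\end{proof}

Now let $Z_1,\dots,Z_n$ be smooth, projective, geometrically simply connected surfaces over $k$. Let $\cH_i\in4\Pic(Z_i)$ be ample, and let $F_i$ be a section of $\cH_i^d$ with smooth divisor. For $e\mid d$ and $t\in k^*$ let $Y^t_{i,e}$ be the cyclic cover
$$F_i=t\,u_i^e,\qquad u_i\in\cH_i^{d/e}.$$
It is smooth. It is also geometrically simply connected, since the fundamental group of the complement of the branch curve is generated by a loop around that curve \cite{No}.

Let $X_e$ be the variety of tuples $(t,(b_i,u_i)_i)$ with $t\in\GG_m$, $b_i\in Z_i$ and $F_i(b_i)=tu_i^e\neq0$, modulo the action $(t,u_i)\mapsto(\gamma^{-e}t,\gamma u_i)$ of $\GG_m$. It is smooth and geometrically integral, and $X_1$ is open in $\prod Z_i$. For $e\mid e'\mid d$, raising the $u_i$ to the power $e'/e$ gives a finite \'etale map $X_{e'}\to X_e$.

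\begin{thm}\label{tower}
Let $k$ be admissible. There is a finite set of places $S_0$ such that, for any finite $S\supset S_0$, a family of zero-cycles $(z_v)_{v\in S}$ on $X_d$ is global as soon as its image on $X_1$ is global.
\end{thm}
\begin{proof}
For each $e$ with $e\ell\mid d$ we shall apply Proposition \ref{generic} to the surfaces $Y^t_{i,e}$, the bundles $\cL_i=\cH_i^{d/e\ell}$ and the sections $u_i$. These do not depend on $t$ geometrically, so we can fix one $m$ for all $e$, $t$ and base points. Note that $\omega\otimes\cL_i^{2m}$ is pulled back from $Z_i$. Let $S_0$ contain the places dividing $2d\ell\infty$ and the places of bad reduction of the $(Z_i,\cH_i,F_i)$. We enlarge $S_0$ so that outside it, and over any extension of the residue field, the following holds for our linear systems.
\begin{itemize}
\item[(a)] If $t$ is a unit, any rational point of the reduction of $Y^t_{i,e}$ with $u_i\neq0$ lies on a smooth member transversal to $u_i=0$.
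\item[(b)] Any rational point of the reduction of $F_i=0$ lies on a member of the corresponding system on $Z_i$ which is smooth and transversal to $F_i=0$ at that point.
\end{itemize}
We also arrange that sections lift from the residue field. All this is possible because the bad members lie in hypersurfaces of bounded degree.

It suffices to pass from $X_e$ to $X_{e'}$ in two cases: $e'=e\ell$, and $e'=d$ with $d/e$ prime to $\ell$. Let $\pi:X_{e'}\to X_e$ have degree $h\ell^b$ with $\ell\nmid h$. Let $(z'_v)$ be a family on $X_{e'}$ with global image, and fix $a$. There is $z\in\CH_0(X_e)$ with $z=\pi_*z'_v+\ell^{a+b}c_v$ for $v\in S$. Hence
$$hz=\pi_*(hz'_v+\ell^a\pi^*c_v).$$
Apply Proposition \ref{moving}, with $L$ linearly disjoint from $k(\mu_\ell)$, and take norms from $L$. Writing $k$ again for $L$, we are reduced to the following statement.

\smallskip
{\em If the points $\xi_v\in X_{e'}(k_v)$, $v\in S$, lie over one point $\xi\in X_e(k)$, then $(\xi_v)$ is global.}
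\smallskip

Represent $\xi$ by $t\in k^*$ and points $x_i\in Y_i(k)$, where $Y_i=Y_{i,e}^t$. Let $b_i\in Z_i(k)$ be the image of $x_i$, and put $f=e'/e$. The cover $s\,y_i^f=u_i$ of $Y_i$ is $Y_{i,e'}^{ts^e}$. The product of these covers maps rationally to $X_{e'}$, and the map is invariant under the diagonal action of $\mu_f$. Each $\xi_v$ is given by some $s_v\in k_v^*$ and points $\xi_{i,v}$ above $x_i$ on the covers with parameter $s_v$.

{\em The case $\ell\nmid f$.} Choose $s\in k^*$ so close to the $s_v$ that we may take $s_v=s$. Let $z_i$ be the fibre of the $i$-th cover above $x_i$, a zero-cycle of degree $f$. Write $f\xi_{i,v}=z_i+p_{i,v}$ and expand the product over $i$. The term with no $p_{i,v}$ is global. The terms with at least two factors $p_{i,v}$ are global by Proposition \ref{symbols}, applied to one of the covers and the product of the others. A term with exactly one such factor has image zero in $X_{e'}$. Indeed, the $z_j$ are $\mu_f$-invariant, so the image of $\xi_{i,v}\times\prod_{j\neq i}z_j$ does not change when $\xi_{i,v}$ is moved in its orbit. Hence $(f^n\xi_v)$ is global.

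{\em The case $f=\ell$.} We choose curves $C_i\subset Y_i$ through $x_i$ by Proposition \ref{generic}. To use Theorem \ref{twist} we need, for each $v\notin S$, an $s_v$ such that $V_i^{s_v}(k_v)\neq\emptyset$ for all $i$. Use the action of $\GG_m$ over $k_v$ to make $0\leq v(t)<e$. Then each $u_i(x_i)$ is integral.

Suppose that $F_i(b_i)$ is not a unit at $v$; this happens for finitely many $v$. We then require $C_i$ to be $v$-adically close to the pull-back of a curve through $b_i$ with reduction as in (b). Consider the closed disc $|u_i|\leq|u_i(x_i)|$, on which $|tu_i^e|<1$. By Hensel's lemma the equation of $C_i$ and the equation $F_i=tu_i^e$ can be solved analytically in $u_i$ on this disc. So the disc embeds in $C_i$. It contains $x_i$ and a $k_v$-point $\beta$ with $u_i=0$. As $v\nmid\ell$, every $J_i[\ell]$-torsor over a closed disc is constant. Hence $x_i-\beta\in\ell J_i(k_v)$. Now $\beta$ is the norm of a ramification point, so $V_i^s(k_v)\neq\emptyset$ for {\em every} $s$.

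If $F_i(b_i)$ is a unit at $v$, then so are $t$ and $u_i(x_i)$. By (a), choosing the curves successively, we can ensure that at each $v\notin S$ at most one of the marked curves with such an index $i$ has bad reduction. Let $s_v=u_i(x_i)$ for this index if it exists, and let $s_v=1$ otherwise. Then $x_i$ lifts to $C_i^{s_v}$. For the remaining indices the torsors have points by the previous paragraph or by Lemma \ref{local}.

Thus the ramified case of Theorem \ref{twist} applies, after an extension of degree prime to $\ell$. We claim that for each $I\subset\{1,\dots,n\}$ and all $p_i\in\cP_i$, the image in $X_{e'}$ of the family
$$\prod_{i\in I}p_{i,w}\times\prod_{i\notin I}\xi_{i,w},\qquad w|S,$$
is congruent modulo $\ell^a$ to a zero-cycle over $K$. We use descending induction on $I$. By Corollary \ref{nak} we may assume that the $p_i$ come from $P_i^s(K)$, for an $s$ such that there are points $z_i\in V_i^s(K)$ for all $i\notin I$. (If $I$ is empty, use Theorem \ref{twist} with all $y_i=\theta_i$.) These classes are represented by divisors over $K$, so $\prod_{i\in I}p_i\times\prod_{i\notin I}z_i$ is a zero-cycle on $\prod C^s_{i,K}$. The local isomorphisms $C_i^s\simeq C_i^{s_v}$ all use the same root of $s/s_v$, so they commute with the maps to $X_{e'}$. Since $z_i-\xi_i\in\cP_i$, this cycle differs from our family by terms with larger $I$. This proves the claim. The case $I=\emptyset$ is the required statement, as $[K:k]$ is prime to $\ell$.
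\end{proof}

\section{The local-global principle}\label{HP}

We shall use the following consequence of the theorems of Saito--Sato \cite{SS} and Kato--Saito \cite{KS83}. Let $Y$ be a smooth complete intersection of dimension at least $2$ over the ring of integers of $k_v$, where $v\nmid\ell$. Then the group $A_0(Y_{k_v})$ of zero-cycle classes of degree $0$ is $\ell$-divisible. Indeed, modulo $\ell$ it equals $A_0$ of the special fibre, and this vanishes because the special fibre is geometrically simply connected.

Let $X$ be as in the Main Theorem, and put $b=(1,0,\dots,0)\in k^{r+2}$. Consider tuples $\psi_j$ of quartic forms in $r+2$ variables, one form for each variable in $\mathbf x_j$. Call $\psi_j$ {\em regular} if the following conditions hold: the forms have no common zero in $\PP^{r+1}$; the vector $\Phi_j\psi_j(b)$ is non-zero; the equations $\Phi_j\psi_j=0$ define a smooth curve in $\PP^{r+1}$; and the $r-1$ equations expressing that $\Phi_j\psi_j$ is proportional to $\Phi_j\psi_j(b)$ define a smooth surface $Z_j$. By Bertini's theorem this is a non-empty open condition.

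Fix $\ell$. Let $S_1$ be a finite set of places containing those dividing $\ell\infty$. We take it so large that regular tuples exist over every residue field outside $S_1$, and that the smooth curves just mentioned have points over these fields and their finite extensions.

\begin{prop}\label{points}
Let $L$ be an admissible finite extension of $k$, and let $S$ be a finite set of places of $L$ containing those above $S_1$. Then every family of points $\xi_v\in X(L_v)$, $v\in S$, is global.
\end{prop}
\begin{proof}
Fix $a$ and write $\xi_v=(\mathbf x_{0,v},\dots,\mathbf x_{r,v})$. Each $\Phi_j$ is a geometrically surjective map of affine spaces. So by continuity we may assume that any $r$ of the vectors $\Phi_j(\mathbf x_{j,v})$ are independent. Choose regular $\psi_0,\dots,\psi_r$ over $L$ successively, with $\psi_j(b)$ close to $\mathbf x_{j,v}$ for $v\in S$. We also require that at each place outside $S$ at most one of them has non-regular reduction.

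There are unique $\kappa_j\in L^*$ with $\kappa_0=1$ such that the vectors $\mathbf v_j=\kappa_j\Phi_j\psi_j(b)$ have sum zero. They are close to $1$ at $S$. On $Z_j$ write $\Phi_j\psi_j=F_j\mathbf v_j$. Then $F_j$ is a section of $\cH_j^d$, where $\cH_j=\OO(4)$, and its divisor is smooth. Form the varieties $X_e$ of Section \ref{WA} for these $r+1$ surfaces. The formula $\mathbf x_j=\psi_j(b_j)/u_j$ defines a morphism $X_d\to X$, because it gives $\Phi_j(\mathbf x_j)=t\mathbf v_j$.

For $v\in S$ take $t=1$, $b_j=b$, and $u_j=\kappa_j^{-1/d}$ close to $1$. This is a point $\xi'_v\in X_d(L_v)$ above $(b,\dots,b)\in X_1(L)$. Its image in $X$ is close to $\xi_v$.

Let $S_0$ be given by Theorem \ref{tower}, and let $v\in S_0\setminus S$. Choose $j_0$ such that $\psi_j$ has regular reduction at $v$ for all $j\neq j_0$. Put $b_{j_0}=b$, $u_{j_0}=1$ and $t=F_{j_0}(b)$. For $j\neq j_0$ the curve $F_j=0$ has an $L_v$-point. So the smooth surface $Y^t_{j,d}$ has $L_v$-points, and hence has some with $u_j\neq0$. We obtain a point $\xi'_v\in X_d(L_v)$. As $A_0(Z_{j,L_v})$ is $\ell$-divisible for $j\neq j_0$, its image in $X_1$ is congruent to $(b,\dots,b)$ modulo every power of $\ell$.

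By Theorem \ref{tower} the family $(\xi'_v)_{v\in S\cup S_0}$ is global. Its direct image on $X$ is congruent to $(\xi_v)$ modulo $\ell^a$ at $S$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Since $k$ has a real place, it is admissible for every prime. Let $\ell^a$ be a prime power exactly dividing $nd$, and enlarge $S$ to contain $S_1$. Adding $\ell^a$ times effective cycles of a common degree, we make the $z_v$, $v\in S$, effective of one degree $\nu>0$. Each of them is then the norm of a point of $X$ over an \'etale $k_v$-algebra of degree $\nu$. By Krasner's lemma and weak approximation there is a field $L/k$ of degree $\nu$ with these completions. We make it totally ramified at an auxiliary place not dividing $\ell$, so that it is admissible. Apply Proposition \ref{points} over $L$ and take the norm. This gives a zero-cycle on $X$ congruent to the $z_v$ modulo $\ell^a$ at $S$.

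By the Chinese remainder theorem there is a zero-cycle $z$ congruent to the $z_v$ modulo $nd$ at $S$, which we may assume non-empty. Its degree is congruent to $\delta$ modulo $nd$. Now $X$ has a zero-cycle of degree $d^r$, a linear section. Running the same argument with $nd^r$ in place of $nd$, which has the same prime factors, and adding a multiple of $n$ times this cycle, we obtain $\deg z=\delta$. This proves the first assertion.

Finally, take an element of the middle term of (E) with image zero. It is orthogonal to $\Br(k)$. So its components have one degree $\delta\in\widehat\ZZ$ at all finite places, and degree $\delta$ modulo $2$ at the real places. Then $\delta$ is divisible by the least common multiple $I$ of the local indices of $X$. By the first assertion $X$ has a zero-cycle of degree $I$, so we may assume that $\delta=0$. For each $\ell$ we have $A_0(X_{k_v})/\ell=0$ for almost all $v$. Hence, again by the first assertion, the map $A_0(X)\to\prod_vA_0(X_{k_v})$ is surjective modulo $\ell$. It is therefore surjective on $\ell$-adic completions. As this holds for every $\ell$, the complex (E) is exact.
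\end{proof}

\end{document}
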